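\documentclass[aps,pra,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{The Universal Two--Bit Gates for Quantum Computation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all the two--bit gates, and all the sets of such gates, that are universal without ancillas on four or more qubits. The exceptions form six explicit families. The proof analyses the group generated on four qubits, and an example shows that three qubits are not always enough. As an application, Barenco's gate $A(\phi,\alpha,\theta)$ is universal with ancillas exactly when $\sin\alpha\sin2\theta\neq0$.
\end{abstract}

\maketitle

It has been known since 1995 that a single interaction between pairs of qubits can suffice for quantum computation~\cite{B95,SW95}, and that almost any interaction will do~\cite{DBE95,L95}. The gates used in practice, however, are far from generic. They have symmetries, and their angles are tuned to rational multiples of $\pi$. A theorem about almost all gates does not say whether a given one is universal, and one would like to know the exceptions.

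Let $\Gamma$ be a set of two--bit gates, each of which may be applied to any ordered pair of qubits. A one--bit gate $u$ is counted as $u\otimes1$, and overall phases are ignored. We call $\Gamma$ {\em $n$--universal\/} if its networks on $n$ qubits approximate every unitary operation on those qubits. We call it {\em universal with ancillas\/} if every unitary operation can be approximated with the help of extra qubits that start in computation basis states and are returned to them, up to the error allowed. The first property implies the second.

In classical logic, Post showed that a set of gates is complete unless it lies in one of five families~\cite{P41}. In the quantum case, following Deutsch~\cite{D89} and DiVincenzo~\cite{DV95}, Barenco~\cite{B95} proved that the controlled--$U$ gate $A(\phi,\alpha,\theta)$ with
\begin{equation}
U=e^{i\alpha}\begin{pmatrix}\cos\theta&-ie^{-i\phi}\sin\theta\\-ie^{i\phi}\sin\theta&\cos\theta\end{pmatrix}
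\label{barenco}
\end{equation}
is universal with ancillas under irrationality conditions on the angles. Kaarsgaard~\cite{K25} treated one rational case, controlled--$\sqrt X$, by a catalytic embedding. If all one--bit gates are supplied as well, any entangling gate is universal~\cite{BB02}. Without that help less is known. Childs, Leung, Man\v{c}inska and Ozols~\cite{CLMO} classified the $2$--universal Hamiltonians and found several obstructions on three qubits. The classification for large registers remained open even for Hamiltonians~\cite{BMZ16}. Ivanyos~\cite{I07} showed that a set of two--bit gates that is $n$--universal for some $n$ is $257$--universal, and Karamchedu, Fox and Gottesman~\cite{KFG25} lowered this number to $17$. Neither result describes the exceptions. Liu and Meng~\cite{LM26} have classified gate sets by a different property, the hardness of computing their amplitudes exactly.

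In this paper we give the full list of exceptions, and lower the number $17$ to its optimal value $4$. We then find exactly which controlled gates are universal with ancillas, which removes all irrationality conditions from Barenco's theorem.

Write $S$ for the swap and $X,Y,Z$ for the Pauli matrices. Consider the two--bit gates that are, up to a phase,
\begin{itemize}
\item {\em local\/}: of the form $u\otimes u'$ or $(u\otimes u')S$;
\item {\em classical\/}: a permutation matrix times a diagonal matrix;
\item {\em Clifford\/}: normalising the group of Pauli operators;
\item {\em real\/}: a matrix with real entries;
\item {\em parity\/} gates: commuting or anticommuting with $Z\otimes Z$;
\item {\em vacuum\/} gates: having $|00\rangle$ as an eigenvector.
\end{itemize}
We say that $\Gamma$ lies in one of these families if all its gates do after one change of orthonormal basis of $\C^2$, the same for every gate and every qubit.

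\medskip\noindent{\bf Theorem 1.} {\em Let $n\geq4$. A set of two--bit gates is $n$--universal if and only if it lies in none of the six families.}\medskip

Each of the six properties has an evident $n$--qubit form that is inherited by networks and their limits, so the condition is necessary. To prove it sufficient we use the standard reduction of a linear group through its normal subgroups~\cite{A84,GT05}. Most of the work is to show that any structure preserved on four qubits comes from a structure on a single qubit. The last step uses published character tables, and only there do we depend on the classification of finite simple groups.

Let $H\subset U(4)$ be the closed group generated by $\Gamma$, $S$ and the phases. Let $G\subset U(16)$ be the closed group generated by the operators $g_{ij}$ with $g\in H$, where subscripts name the qubits acted on. As in~\cite{I07}, adding the swap costs nothing: the closed group generated without it has finite index in $G$, and $U(16)$ is connected. Since two--bit unitaries generate all others~\cite{DV95}, it is enough to prove $G=U(16)$. We assume from now on that $\Gamma$, and hence $H$, lies in none of the families.

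Let $s$ be the singlet and $\Sigma$ the symmetric subspace of $\C^4$. We identify a $2\times2$ matrix $x$ with the vector $(x\otimes1)s$, and $k\in\C^3$ with the matrix $k\cdot\sigma$. Thus $s=1$ and $\Sigma=\C^3$. The dot product is always bilinear. A vector $k\in\Sigma$ is a product $\xi\otimes\xi$ when $k\cdot k=0$. It is maximally entangled when it is a multiple of a vector in $\mathbb R^3$, and we then call it {\em real}. With $\sigma$ acting on the first qubit,
\begin{equation}
\langle s|\sigma|k\rangle=k,\qquad\langle k|\sigma|k'\rangle=-i\,\bar k\times k',
\label{elements}
\end{equation}
and the second formula also holds for the second qubit. For a unit vector $e\in\mathbb R^3$, the plane spanned by $s$ and $e$ is the $-1$ eigenspace of $(e\cdot\sigma)\otimes(e\cdot\sigma)$.

Decompose $\C^4=K_0\oplus K_1\oplus\cdots$ into irreducible subspaces of $H$. Since $(1-S)/2$ projects on $s$, one of them, $K_0$, contains $s$, and the others lie in $\Sigma$. There is no invariant line $\C\,\xi\otimes\xi$ (vacuum), and no invariant plane spanned by $s$ and a real vector (parity). The $K_i$ are inequivalent. Indeed, $S\neq1$ only on $K_0$, and two equivalent summands of $\Sigma$ would span a plane on which $H$ is scalar, whereas every plane in $\Sigma$ contains a product vector. Hence $H$ spans all the block diagonal operators.

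Note also that $H$ and any one projector $|\xi\rangle\langle\xi|\otimes1$ together act irreducibly. For if $\xi=|0\rangle$, a common invariant subspace is a sum of some of $\C|00\rangle$, $\C|11\rangle$ and ${\rm span}(|01\rangle,|10\rangle)$, and none of these three is invariant.

Fix an orthonormal basis $k_1,k_2,k_3$ of $\Sigma$, each vector lying in some $K_i$. If $\dim K_0>1$ we take $k_1$ to be a non--real vector of $K_0$. If $\dim K_0=1$ we take all three to be non--real. The excluded planes are the only obstacle to such a choice.

We first show that four qubits have no hidden symmetry.

\medskip\noindent{\bf (A)} {\em If $T$ is unitary or antiunitary and $TgT^{-1}\propto g$ for all $g\in G$, then $T$ is a phase. In particular, $T$ is not antiunitary.}\medskip

The swaps have trace $8$, so $T$ commutes with them. Therefore $T(x\otimes s)=\tau x\otimes s$ for an (anti)unitary $\tau$ that commutes with $S$, and we adjust the phase of $T$ so that $\tau s=s$. The unitary $(\tau\otimes\tau)^{-1}T$ commutes with $H_{12}$ and $H_{34}$. By Schur's lemma,
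\[
T(x\otimes y)=\gamma_{il}\,\tau x\otimes\tau y\qquad(x\in K_i,\ y\in K_l),
\]
with phases $\gamma_{il}=\gamma_{li}$ and $\gamma_{0l}=1$. Contracting qubits $2$ and $3$ with the singlet sends $x\otimes y$ to $-\frac12$ times the matrix product $xy$. This contraction intertwines $T$ with $\tau$, so
\begin{equation}
\tau(xy)=\gamma_{il}\,\tau(x)\tau(y).
\label{mult}
\end{equation}

We claim that $\tau$ is multiplicative. To see this we may suppose it linear, composing it with $x\mapsto Y\bar xY$ if necessary. Let $\gamma_{ab}$ now denote the phase belonging to the pair $k_a,k_b$. Put $C_{ab}=k_a\cdot k_b$ and $\delta=\det(k_1,k_2,k_3)$, and define $C'$ and $\delta'$ likewise from the vectors $\tau k_a$. The matrix $C$ is symmetric and unitary, and $k_a$ is real exactly when row $a$ has no nonzero off--diagonal entry. The scalar part of Eq.~(\ref{mult}) reads $C_{ab}=\gamma_{ab}C'_{ab}$. The vector part reads $\tau(k_a\times k_b)=\gamma_{ab}\,\tau k_a\times\tau k_b$, where $k_a\times k_b=\delta\bar k_c$ for cyclic $(a,b,c)$. Taking its inner product with $\tau k_d$ gives
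\begin{equation}
\gamma_{ab}\gamma_{cd}=\delta/\delta'\qquad\text{whenever }\{a,b,c\}=\{1,2,3\}\text{ and }C_{cd}\neq0 .
\label{phases}
\end{equation}
If $\dim K_0>1$, then $\gamma_{1b}=1$ for all $b$ and, say, $C_{12}\neq0$. Equation~(\ref{phases}) gives in turn $\delta=\delta'$, $\gamma_{23}=1$, and $\gamma_{dd}=1$ when $C_{dd}\neq0$.

If $\dim K_0=1$, no off--diagonal entry of $C$ vanishes: $C_{12}=0$ would force $C_{13}\bar C_{23}=0$ and make $k_1$ or $k_2$ real. Equation~(\ref{phases}) then shows that every $\gamma_{ab}$ with $C_{ab}\neq0$ has one value $\gamma$, and that $\gamma^2=\delta/\delta'$. Determinants in $C=\gamma C'$ give $\gamma^4=\gamma^3$, so $\gamma=1$. In either case, when $C_{dd}=0$ the matrices $k_d$ and $\tau k_d$ both square to zero. The claim follows.

An isometric automorphism of the $2\times2$ matrices, linear or antilinear, is conjugation by a unitary or antiunitary $j$. Thus $\tau\propto j\otimes j$, and $j\otimes j$ commutes with $H$ up to phases. Suppose that $j$ is unitary, with eigenvalue ratio $\lambda\neq1$. If $\lambda=-1$, we are in the parity family. Otherwise the spectrum $(1,\lambda,\lambda,\lambda^2)$ has a unique double point, so the commutation is exact and we are in the vacuum family.

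Suppose that $j$ is antiunitary. The same argument shows that $j^2$ is a scalar, so $j^2=\pm1$, and each gate can be rephased to commute with $j\otimes j$. If $j^2=1$, the gates are real in some basis. If $j^2=-1$, they are real in the magic basis of Bell states, hence local~\cite{M02}.

So $j$ is a scalar and $\tau=1$. Now Eq.~(\ref{mult}) gives $\gamma_{il}=1$ unless $K_iK_l=0$, which would make $K_i=K_l$ a product line. Hence $T=1$, proving (A).

\medskip\noindent{\bf (B)} {\em $G$ is irreducible. A space of operators that is invariant under conjugation by $G$, and whose elements commute with $S_{12}$, consists of scalars.}\medskip

The commutant of $G$ is spanned by unitaries, so (A) gives the first statement. In the second, all swaps act trivially on the space. Then $H_{12}$ and $H_{34}$ act on it in the same way, and they commute, so $G$ acts through an abelian group. The space is therefore spanned by joint eigenvectors $T$. For each of them $T^\dagger T$ is a scalar, and (A) applies.

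Call a group $\mathcal P$ of unitaries, containing the phases, {\em Pauli--like\/} if $G$ normalises it and any two of its elements commute or anticommute.

\medskip\noindent{\bf (C)} {\em A Pauli--like group cannot contain $Z_1Z_2$, in any basis of $\C^2$.}\medskip

Suppose that it does. Let $N\subset U(4)$ be generated by the phases and the operators $x=g(Z\otimes1)g^\dagger$, $g\in H$. It contains $Z_1$ and $Z_2$, and $H$ normalises it. For each generator, $\mathcal P$ contains $x_{12}Z_3$ and its images under permutations of the qubits. Hence, for all $x,x'\in N$, the operator $x_{12}$ commutes up to sign with both $x'_{12}$ and $x'_{13}$.

If $N$ is abelian, it spans the diagonal matrices, and $H$ is classical. If $N$ is non--abelian and reducible, its invariant subspaces are spanned by basis vectors and have even dimension. There are then just two proper ones, and $H$ permutes them. Since $S\in H$, they are the eigenspaces of $Z\otimes Z$, and $H$ is in the parity family.

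If $N$ is irreducible, it spans all $4\times4$ matrices. Conjugation by $x_{12}$ then preserves the algebra of qubits $1,3$ as well as that of qubits $1,2$, and so that of qubit $1$ (compare~\cite{BV05}). Therefore $x=u\otimes u'$. The first factors $u$ act irreducibly and commute up to sign, so they form the Pauli group in some basis. By swapping, so do the second factors. Thus $N$ is the two--qubit Pauli group and $H$ is Clifford. This proves (C).

The main step is the following.

\medskip\noindent{\bf (D)} {\em Neither of these cases occurs: {\rm (I)} $\C^{16}$ is an orthogonal sum of two or more blocks that $G$ permutes; {\rm (II)} $G$ normalises an irreducible group $E$, containing the phases, for which $M=E/U(1)$ is elementary abelian of order $256$.}\medskip

In case I let $\mathcal P$ consist of the operators that are $\pm1$ on each block, times phases. In case II let $\mathcal P=E$. Both are Pauli--like, and we shall contradict (C). We begin by finding a Hermitian involution $z_{12}\in\mathcal P$ that commutes with $S_{12}$ and $H_{34}$, and whose permuted copies $z_{ij}$ satisfy
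\begin{equation}
z_{12}=-1\ \text{ on }s\otimes\C^4,\qquad z_{12}z_{23}=z_{13}.
\label{cocycle}
\end{equation}

In case I the blocks have a common dimension $d$. By (B), $S_{12}$ moves some block. Its $-1$ eigenspace has dimension $4$, so $d\leq4$. We claim that on each block $B$ one of $S_{12},S_{13},S_{23}$ is the identity. Three qubits have no antisymmetric state, so the claim holds unless the $3$--cycle $(123)$ preserves $B$ and acts on it non--trivially. Suppose that it does.

As a representation of the symmetric group $\mathfrak S_4$, $\C^{16}=5[4]+3[3,1]+[2,2]$. If the stabiliser of $B$ lay in $\mathfrak S_3$, the images of $B$ would contain $[2,1,1]$. So it contains the alternating group $\mathfrak A_4$. Let $V_0=[2,2]$ be the spin zero plane, spanned by $s\otimes s$ and by $q=\sum_ae_a\otimes e_a\in\Sigma\otimes\Sigma$, with $e_a$ the standard basis of $\C^3$. Every $\mathfrak A_4$--invariant subspace of $V_0^\perp$ is $\mathfrak S_4$--invariant. Hence, if $B\not\subset V_0$, then $B$ is $\mathfrak S_4$--invariant, has dimension at least $3$ and so equal to $4$, and contains a $-1$ eigenvector of $S_{12}$. This is impossible, because the moved blocks already contain that whole eigenspace.

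So $V_0=B+S_{12}B$, and for $g\in H$ the plane $g_{34}V_0$ is equal or orthogonal to $V_0$. If $\langle s|g|s\rangle\neq0$ it is equal. Then $g_{34}$ preserves the lines of $s\otimes s$ and $q$, so $g$ is scalar on $\Sigma$. If $\langle s|g|s\rangle=0$, the element $gSg^\dagger$ would violate this conclusion. Hence all of $H$ is scalar on $\Sigma$, which is excluded. This proves the claim.

Define $z_{ij}$ to be $+1$ on the blocks where $S_{ij}$ is the identity and $-1$ on the rest. On each block, either one or all three of $S_{12},S_{13},S_{23}$ are the identity, which gives Eq.~(\ref{cocycle}). Every element of $G$ that commutes with $S_{12}$ commutes with $z_{12}$. Also, $S_{12}$ moves every block on which $z_{12}=-1$, since it exchanges $z_{13}$ and $z_{23}=-z_{13}$ there.

In case II, commutation makes $M$ a symplectic space of dimension $8$ over $\mathbb F_2$, and representatives of its elements form an orthogonal basis of operators. For $w\in G$ put $M_w=(w-1)M$. The fixed space of $w$ is $M_w^\perp$. We recall the usual facts about an element with $\tr w\neq0$. It cannot anticommute with an element of $E$, so it commutes with every $P\in E$ whose class it fixes. The trace of conjugation by $w$ is therefore $|\tr w|^2=256/|M_w|$. Since $\tr w=\tr\big((PwP^{-1}w^{-1})w\big)$, the coefficients of $w$ on $M_w$ all have modulus $|M_w|^{-1/2}$, and they exhaust its norm. In particular,
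\begin{equation}
S_{12}=\tfrac12(1+Q_1+Q_2+Q_3)
\label{Qs}
\end{equation}
with Hermitian involutions $Q_a\in E$. They commute because $S_{12}^2=1$. Each is $-1$ on $s\otimes\C^4$, so $Q_1Q_2Q_3=-1$. Every conjugate of $S_{12}$ in $G$ has an expansion of this kind.

If $g,g'\in H$ have nonzero trace, the normalised trace of $g_{12}g'_{34}$ factorises. Hence $|M_{g_{12}g'_{34}}|=|M_{g_{12}}||M_{g'_{34}}|$, and $M_{g_{12}}\cap M_{g'_{34}}=0$. Since the two elements commute, $(g'_{34}-1)(g_{12}-1)M$ lies in this intersection. Therefore
\begin{equation}
M_{g_{12}}\perp M_{g'_{34}}.
\label{perp}
\end{equation}
Now $H_{34}$ permutes $Q_1,Q_2,Q_3$, and by Eq.~(\ref{perp}) its elements of nonzero trace fix them. No element induces a $3$--cycle. Otherwise, as $G/U(1)$ is finite, some element of order $3^m$ would do so. Its trace on $\C^4$ is a sum of four $3^m$--th roots of unity, which is congruent to $4$ modulo a prime above $3$ and so is not zero. Hence $H_{34}$ fixes one of the $Q_a$, which we take as $z_{12}$.

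The class of $z_{12}z_{13}z_{23}$ lies in $M_{S_{23}}$, since $z_{13}=S_{23}z_{12}S_{23}$, and by symmetry it lies in $M_{S_{12}}$. These two planes meet in zero. Indeed, by Eq.~(\ref{Qs}), one or three common terms $Q_a$ would make $\tr(S_{12}S_{23})/4$ even, whereas it equals $1$. So $z_{12}z_{23}=\lambda z_{13}$, and conjugation by $S_{13}$ shows that the three operators commute. Where $z_{12}=1$ we have $S_{12}=1$ and therefore $z_{13}=z_{23}$. Thus $\lambda=1$, which gives Eq.~(\ref{cocycle}).

In both cases $\tr z_{12}=0$. For on the $-1$ eigenspace of $z_{12}$ the swap $S_{12}$ anticommutes with $z_{13}$, so this space has twice the dimension of $s\otimes\C^4$.

Call $v=gs$, for $g\in H$, a {\em root}, and put $r=gSg^\dagger=1-2|v\rangle\langle v|$. We show next that every root is a product or is maximally entangled. Let $p$ and $1-p$ be the eigenvalues of its reduced state. In case II, $\tr(r_{12}r_{13})/16=\frac12[p^2+(1-p)^2]$ is a multiple of $\frac14$ by Eq.~(\ref{Qs}), and we are done.

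In case I, each of $r_{12}$, $S_{23}$, $S_{13}$ exchanges half the blocks in pairs and is the identity on the others. The last two have different pairs, so by symmetry we may take a pair of $S_{23}$ that is not a pair of $r_{12}$. Let $\psi$ be a unit $-1$ eigenvector of $S_{23}$ within this pair. The squared length of its projection on the $-1$ eigenspace of $r_{12}$ is $m/4$, where $m$ counts the blocks of the pair that $r_{12}$ moves. The squared cosines of the principal angles between the two $-1$ eigenspaces are $p/2$ and $(1-p)/2$. So if $m=0$ or $2$, then $v$ is a product. If $m=1$, apply the same reasoning to the one pair of $r_{12}$ that meets ours. Either $v$ is a product, or that pair meets no other pair of $S_{23}$. In the latter event $\psi$ is a principal vector with squared cosine $\frac14$, and $p=\frac12$.

Suppose that some root $v=gs$ is a product, so that $r=1-2\pi\otimes\pi'$ with rank one projectors $\pi,\pi'$. The traceless involution $y=g_{12}z_{12}g_{12}^\dagger\in\mathcal P$ commutes with $H_{34}$. It also commutes with $r_{13}$ and $r_{32}$. In case I this is because they commute with $r_{12}$. In case II, $\tr(r_{12}r_{13})=8$, so the expansions of $r_{12}$ and $r_{13}$ share either all their terms up to sign, or exactly one term $Q$ with the same sign. In the latter event
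\[
r_{12}=\tfrac12(1+Q)+\tfrac12(1-Q)Q',\qquad r_{13}=\tfrac12(1+Q)+\tfrac12(1-Q)Q'',
\]
and $Q'$ commutes with $Q''$ because $r_{12}$ commutes with $r_{13}$. Either way all the terms commute. The argument for $r_{32}$ is the same.

So $y$ commutes with the algebra generated by $H_{34}$, $\pi_1\pi'_3$ and $\pi_3\pi'_2$. This algebra preserves the four joint eigenspaces of $\pi_1$ and $\pi'_2$. No two of them have a common constituent, because the last two generators vanish exactly where $\pi_1$ and $\pi'_2$, respectively, do. On three of them the algebra is irreducible, as noted before (A). Thus $y$ is $\pm1$ on each of those three and, being traceless, on the fourth as well. Hence $\pm y$ is $1-2\pi_1$, $1-2\pi'_2$ or their product. Multiplying $y$ by a permuted copy gives $(1-2\pi_1)(1-2\pi_3)$ or $(1-2\pi'_2)(1-2\pi'_4)$, contrary to (C).

All roots are therefore maximally entangled. They span $K_0$, so $\dim K_0\neq2$, since otherwise $K_0$ would be spanned by $s$ and a real vector. Let $\Pi=(1-z_{12})/2$. Since $S_{ij}=1$ wherever $z_{ij}=1$, Eq.~(\ref{cocycle}) gives $\Pi S_{23}\Pi=\Pi(1+z_{23})/2$ and $\Pi S_{13}\Pi=\Pi(1-z_{23})/2$. Adding these,
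\[
\Pi\,(\sigma_1+\sigma_2)\cdot\sigma_3\,\Pi=0 .
\]
Because $\Pi$ commutes with $H_{34}$, its range is $(s\otimes\C^4)\oplus\bigoplus_iF_i\otimes K_i$, where $F_i\subset\Sigma$ and $\sum_i\dim F_i\dim K_i=4$. By Eq.~(\ref{elements}),
\begin{equation}
(\bar f\times f')\cdot\langle k|\sigma|k'\rangle=0\qquad(f\in F_i,\ k\in K_i,\ f'\in F_l,\ k'\in K_l).
\label{key}
\end{equation}

Suppose that $\dim K_0\geq3$. The dimension count gives $\dim F_0=1$. Taking $k,k'$ among $s$ and $k_1$ produces the vectors $k_1$, $\bar k_1$ and $\bar k_1\times k_1$, which span $\C^3$. So $F_0$ is spanned by a real vector $e$. If $\dim K_0=3$, then $K_1=\C t$ with $t\cdot t\neq0$, and $F_1=\C f$. The vectors $\langle k|\sigma|t\rangle$ with $k\in K_0$ are spanned by $t$ and the products $\bar k\times t$ with $k\perp t$. These span $\C^3$, so $f\propto e$. For both dimensions, $z_{12}=(e\cdot\sigma)\otimes(e\cdot\sigma)$, contrary to (C).

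There remains $\dim K_0=1$, when $H$ commutes with $S$. In case I the operator $z_{12}z_{34}=z_{13}z_{24}=z_{14}z_{23}$ then commutes with $G$. It equals $1$ on $s\otimes s$, so $z_{12}=z_{34}$ and $F_0=\Sigma$. The dimension count leaves one further term $F_l\otimes K_l=\C f\otimes k$. Equation~(\ref{key}) for the indices $(0,l)$ gives $f\propto k$, and for $(l,l)$ it gives $\bar k\times k=0$. So $s$ and the real vector $k$ span an invariant plane, which is excluded.

In case II, $\tr g-\tr Sg=2\langle s|g|s\rangle\neq0$, so $H$ is generated by its elements of nonzero trace. By Eq.~(\ref{perp}) their spaces $M_{g_{12}}$ span at most $4$ dimensions, and together with $M_{S_{23}}$ at most $6$. Some non--scalar $P\in E$ therefore commutes with $H_{12}$ and $S_{23}$. We show that these act irreducibly on the first three qubits. It follows that $P$ is a Pauli operator on qubit $4$, again contrary to (C).

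Compressing $|k_a\rangle\langle k_a|_{12}$ to $\C^2\otimes s$ gives half the reduced state of $k_a$. Its Bloch vector $m_a=-i\bar k_a\times k_a$ is nonzero and satisfies $m_a\cdot k_a=0$. The $k_a$ span $\C^3$, so the $m_a$ are not all parallel, and the compressions act irreducibly on $\C^2\otimes s$. Hence, of two complementary invariant subspaces, one is orthogonal to $\C^2\otimes s$ and so consists of symmetric states. If it is nonzero it contains some $K_i\otimes\xi$. This forces $K_i=\C\,\xi\otimes\xi$, which is excluded. The proof of (D) is complete.

We can now finish the proof of Theorem 1. Let $N$ be a non--scalar closed normal subgroup of $G$. By (D) it has only one isotypic component. If it were reducible, $G$ would preserve a factorisation $\C^a\otimes\C^b$ with $a,b\geq2$, and $S_{12}=x\otimes y$ with involutions $x$ and $y$. By (B) neither is a scalar, so $8=|\tr S_{12}|\leq(a-2)(b-2)\leq4$. Hence $N$ is irreducible.

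If $G/U(1)$ is infinite, take $N$ to be the identity component of $G$. Otherwise take $N/U(1)$ to be a minimal normal subgroup of $G/U(1)$. If the latter is abelian, irreducibility makes it elementary abelian of order $16^2$, which (D) excludes. In every other case $L=[N,N]$ is irreducible and is a central product of simple compact Lie groups or of finite quasisimple groups. The group $G$ permutes the factors transitively, since otherwise it would have a reducible non--scalar normal subgroup. So $\C^{16}$ is a tensor product of one, two or four spaces of equal dimension. The representation of $L$ is not self--dual. If it were, an antiunitary commuting with $L$ would exist and be unique up to phase, contrary to (A).

Four factors would lie in $SU(2)$ and give a self--dual representation. With two factors, an operator that exchanges them has trace of modulus at most $4$. So $S_{12}$ preserves them and, by the bound above, is non--scalar on exactly one. Then $H_{34}$, which commutes with $S_{12}$, cannot exchange them either. Neither can $G$, contradicting transitivity. Thus $L$ has a single factor.

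The simple compact Lie groups with a non--self--dual irreducible representation of degree $16$ are $SU(16)$ and ${\rm Spin}(10)$. By the tables of Hiss and Malle~\cite{HM01}, the finite quasisimple groups with a faithful one are
\[
SL_2(31),\quad PSL_3(3),\quad M_{11},\quad M_{12},\quad 2.\mathfrak A_{11}.
\]
For these five groups, no outer automorphism fixes such a character, and the character has modulus at most $4$ on every non--central element whose square is central~\cite{ATLAS}. The same is true of ${\rm Spin}(10)$. Its outer automorphism exchanges the half--spin characters $\frac12\big[\prod2\cos\frac{\theta_a}2\pm\prod2i\sin\frac{\theta_a}2\big]$. On the elements in question the five angles $\theta_a$ are a mixture of $0$ and $\pi$, or are all $\pm\pi/2$, which gives modulus $0$ or $4$. In these six cases, therefore, $G=U(1)L$, and $G$ has no involution of trace $8$. Since $S_{12}$ is such an involution, $L=SU(16)$. Theorem 1 is proved.

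Applying the theorem to $\{e^{ith}:t\in\mathbb R\}$ settles the question for Hamiltonians. {\em For $n\geq4$, a two--qubit Hamiltonian $h$ is $n$--universal up to phase unless, in some basis of $\C^2$, it is a sum of one--qubit terms, is a constant plus a purely imaginary matrix, commutes with $Z\otimes Z$, or has the eigenvector $|00\rangle$.} Obstructions of these four kinds appear in~\cite{CLMO}. They are thus the only ones from four qubits on. On three qubits there is another.

\medskip\noindent{\bf Theorem 2.} {\em Let $\psi=(|01\rangle+|10\rangle)/\sqrt2$, $\chi=|00\rangle+(1+i)|11\rangle$ and $h=|\psi\rangle\langle\chi|+|\chi\rangle\langle\psi|$. The gate $e^{ih}$, and the Hamiltonian $h$, are $4$--universal but not $3$--universal.}\medskip

The eigenvalues of $h$ are $0,0,\pm\sqrt3$, so the powers of $e^{ih}$ are dense in $\{e^{ith}\}$. The operator $h$ commutes with $S$ and anticommutes with $Z\otimes Z$. Its symmetric eigenvectors are $\sqrt3\psi\pm\chi$ and the null vector $(1-i)|00\rangle-|11\rangle$. All three are entangled, so $h$ has no eigenvector $\xi\otimes\xi$ and is not a sum of one--qubit terms.

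The two remaining obstructions require an operator $j\otimes j$ that commutes with $h$, with $j$ a non--scalar unitary involution, or anticommutes with $h$, with $j$ antiunitary. It must preserve the line of the symmetric null vector, whose Schmidt coefficients differ. So $j$ preserves the lines of $|0\rangle$ and $|1\rangle$. In the unitary case $j=\pm Z$, which fails. In the antiunitary case we may take $j$ to be complex conjugation followed by ${\rm diag}(e^{i\varphi},e^{-i\varphi})$. Then $j\otimes j$ fixes $\psi$ and must send $\chi$ to $-\chi$, which would require $1-i=1+i$. Hence $h$ is $4$--universal.

For three qubits, let $k_0=s,k_1,k_2,k_3$ be an orthonormal eigenbasis of $h$. The Bloch vectors of its reduced states sum to zero, and that of $s$ vanishes, so they lie in a plane. Let $j$ be the antiunitary that reflects the Bloch sphere in this plane. Since $(j\otimes j)k_a$ and $k_a$ have the same reduced state, $(j\otimes j)k_a\propto(1\otimes u_a)k_a$ with $u_a\in SU(2)$ and $u_0=1$. The operator
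\[
T=\sum_a(1\otimes u_a\otimes u_a)\big(|k_a\rangle\langle k_a|\otimes1\big)
\]
is therefore unitary. It is the identity on $s\otimes\C^2$. Since $u_a\otimes u_a$ fixes the singlet, $T^\dagger$ is the identity on $\C^2\otimes s$. These two spaces span the complement of the symmetric states, so $T$ commutes with all permutations of the qubits.

The antiunitary $J=(j\otimes j\otimes j)^{-1}T$ also commutes with them, and it preserves each $k_a\otimes\C^2$. Hence it commutes with every $h_{ij}$, and $Z_1Z_2Z_3J$ commutes with every $e^{ith_{ij}}$. Every three--qubit network thus has a spectrum that is closed under complex conjugation. Most unitaries lack this property, whatever their phase, and Theorem 2 follows.

We return finally to Barenco's gates. They fix $|00\rangle$, so they need ancillas.

\medskip\noindent{\bf Theorem 3.} {\em A controlled--$U$ gate is universal with ancillas if and only if $U$ has no zero entry and at least one non--real diagonal entry. In particular, the gate of Eq.~(\ref{barenco}) is universal with ancillas if and only if $\sin\alpha\sin2\theta\neq0$.}\medskip

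If $U$ has a zero entry, every network maps basis states to basis states. If it has none and its diagonal is real, then $U_{01}U_{10}$ is real, and rephasing $|1\rangle$ makes every network real. Neither kind of network is universal with basis state ancillas.

Conversely, suppose that the conditions hold. Write $\Lambda=P_0\otimes1+P_1\otimes U$ for the gate, with $P_b=|b\rangle\langle b|$. Let $H^*$ be the closed group of two--bit operations that it can approximate with ancillas. A control in the state $|1\rangle$ shows that $U\otimes1\in H^*$. By Theorem 1 it suffices to exclude the six families for $H^*$.

The gate $\Lambda$ is not local. If it were classical in a basis other than the computation basis, it would map products of the new basis vectors to such products. These vectors would then be eigenvectors of $U$ with eigenvalues $\pm1$, and $U$ would have a real diagonal. If $\Lambda$ were Clifford in some basis, $P_0\otimes P+P_1\otimes UPU^\dagger$ would be a Pauli product for every Pauli operator $P$ of that basis. Then $U$ and $Z$ would both be Pauli operators of that basis, up to phase, and $U$ would have a zero entry. If $j\otimes j$ commutes with $\Lambda$ up to a phase, comparing first factors shows that $j$ commutes with $P_0$, and then with $U$. A unitary $j$ must be a scalar, and an antiunitary $j$ makes the diagonal of $U$ real. This excludes the parity and real families.

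Suppose then that $\xi\otimes\xi$ is an eigenvector of all of $H^*$. Then $\xi$ is an eigenvector of $U$, so it is not a basis vector, and applying $\Lambda$ shows that $U\xi=\xi$. Thus $U=1+(\lambda-1)|\zeta\rangle\langle\zeta|$ with $\zeta\perp\xi$, $\lambda\neq\pm1$ and $0<x<1$, where $x=|\langle1|\zeta\rangle|^2$.

On the plane $\C^2\otimes\zeta$, the gates $U\otimes1$ and $\Lambda$ act as rotations by $\arg\lambda$ about axes at an angle with cosine $2x-1$. On the plane spanned by $|1\rangle\otimes\zeta$ and $\zeta\otimes|1\rangle$, the gates $\Lambda$ and $S\Lambda S$ do the same with cosine $2x^2-1$. Two such rotations generate a dense subgroup of $SO(3)$ unless they lie in a polyhedral group. In that event $\lambda$ has order $3$, $4$ or $5$, and $x$ (or $x^2$) belongs respectively to
\[
\big\{\tfrac13,\ \tfrac23,\ \tfrac{3\pm\sqrt5}6\big\},\qquad\big\{\tfrac12\big\},\qquad\big\{\tfrac{5\pm\sqrt5}{10}\big\}.
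\]
None of these sets contains both a number and its square. So the Lie algebra of $H^*$ is non--abelian.

Let $ih$ belong to this Lie algebra, and let $\rho$ be the reduced state of one qubit of a state that we can prepare from ancillas. As in density matrix exponentiation~\cite{LMR14}, prepare $m$ copies of that state and apply $e^{ith/m}$ between a data qubit and the chosen qubit of each copy. The component in which all the copies are unchanged is
\[
\big(1+ith_\rho/m+O(m^{-2})\big)^m\longrightarrow e^{ith_\rho},\qquad h_\rho=\tr_2[h(1\otimes\rho)].
\]
The limit is unitary, so the other components vanish and the preparations can be undone. Thus $e^{ith_\rho}\otimes1\in H^*$, and $h_\rho$ commutes with $|\xi\rangle\langle\xi|$.

The available states $\rho$ span all Hermitian matrices. They include $P_0$, $P_1$ and $UP_0U^\dagger$. Using the last as the control of $\Lambda$, with a suitable basis state as target, multiplies its nonzero off--diagonal entry by a non--real number. Hence $h$ commutes with $|\xi\rangle\langle\xi|\otimes1$ and, by symmetry, with $1\otimes|\xi\rangle\langle\xi|$. The Lie algebra is then diagonal in a product basis, and so abelian. This contradiction proves Theorem 3.

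A simple example is $A(0,\pi/4,\pi/4)$, the controlled--$\sqrt X$ gate of~\cite{K25}. More generally, an experiment may use any convenient rational angles with $\sin\alpha\sin2\theta\neq0$. If $1$ is not an eigenvalue of $U$, the proof shows that a single ancilla suffices on every register of four or more qubits.

Two questions remain. We have not listed all the further obstructions that arise on exactly three qubits. Nor have we determined, beyond the controlled gates, which members of the real, parity and vacuum families become universal with ancillas or with an encoding.

\end{document}
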